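\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Loops of diffeomorphisms of $S^2 \times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the fundamental group of the diffeomorphism group of $S^2 \times S^2$ is not finitely generated: it surjects onto a free abelian group of infinite rank. The same holds for the fundamental groups of the spaces of positive scalar curvature metrics, of embedded $2$-spheres and of monotone symplectic forms on $S^2 \times S^2$. The loops are detected by Seiberg--Witten invariants of $2$-parameter families. As $b_+ = 1$, these invariants depend on a chamber, and we use the zero chamber of spin$^c$-structures whose Chern class has square zero and large divisibility. The families are obtained from symplectic $4$-manifolds by surgery on two moving circles.
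\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, oriented, simply-connected smooth manifold and let $\Diff(X)$ be its group of orientation preserving diffeomorphisms, with the $\mathcal{C}^\infty$-topology. A basic question about this group is whether its homotopy groups are finitely generated. In even dimensions at least six they always are, by a theorem of Bustamante--Krannich--Kupers \cite{bkk}.

In dimension four the answer can be negative. Ruberman found simply-connected $4$-manifolds with infinitely generated Torelli groups \cite{rub1,rub2}, and Auckly--Ruberman \cite{ar} found summands $\mathbb{Z}^\infty$ in $\pi_k(\Diff(X))$ for suitable large connected sums $X$. Here $\mathbb{Z}^\infty$ is the free abelian group on countably many generators. Baraglia \cite{bark3} showed that $\pi_1(\Diff(K3))$ has infinite rank, and Lin \cite{lin} proved the same for many other complex surfaces. Mapping class groups which are not finitely generated were found by Baraglia \cite{bar} and Konno \cite{kon}, and Baraglia--Tomlin \cite{bt} reduced the size of such examples to $2\mathbb{CP}^2 \# 10\overline{\mathbb{CP}^2}$. See \cite{survey} for a survey.

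These arguments need room in the second homology, either to accommodate an exotic $4$-manifold together with $S^2 \times S^2$ summands, or to accommodate infinitely many classes of square $-2$. They do not apply to the smallest $4$-manifolds. For these one has non-triviality results. Watanabe \cite{wat} found non-zero rational homotopy classes in $\Diff(S^4)$ beyond those of $SO(5)$, and Lin--Xie \cite{lx} studied his classes on other $4$-manifolds. Kang--Park--Taniguchi \cite{kpt} recently found an exotic diffeomorphism of $S^4$. To our knowledge, no closed simply-connected $4$-manifold with $b_2 \le 2$ was known to have an infinitely generated group $\pi_k(\Diff(X))$, for any $k$. Our first result shows that $S^2 \times S^2$ is one.

\begin{theorem}\label{thm:main1}
There is a surjective homomorphism
\[
\pi_1(\Diff(S^2 \times S^2)) \to \mathbb{Z}^\infty .
\]
Moreover, $\pi_1(\Diff(S^2 \times S^2))$ is not finitely generated as a module over the mapping class group $\pi_0(\Diff(S^2 \times S^2))$.
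\end{theorem}

The intersection form of $S^2 \times S^2$ has only four automorphisms. So, in contrast with \cite{bark3,lin}, our infinitely many independent classes do not arise by moving one class around with diffeomorphisms.

The loops remain independent when they act on geometric structures. This gives our second result.

\begin{theorem}\label{thm:main2}
The fundamental group of each of the following spaces surjects onto $\mathbb{Z}^\infty$.
\begin{itemize}
\item[(1)]{The space of metrics of positive scalar curvature on $S^2 \times S^2$, and the space of metrics of positive Ricci curvature, based at the product of round metrics.}
\item[(2)]{The space $\Emb(S^2 , S^2 \times S^2)$ of smooth embeddings, based at the inclusion of a factor.}
\item[(3)]{The space of symplectic forms on $S^2 \times S^2$ isotopic to the product form whose factors have equal area.}
\end{itemize}
\end{theorem}

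For large connected sums, results like (1) and (2) are due to Auckly--Ruberman \cite{ar}. We do not decide whether our loops are null-homotopic in the homeomorphism group. Nor do we decide whether $S^2 \times S^2$ has an exotic diffeomorphism, a question raised in \cite{kpt}.

\subsection{Outline of the proofs of the main results}
The method of detection is that of Baraglia--Tomlin \cite{bt}. When $b_+$ is small, families Seiberg--Witten invariants depend on a chamber. They observed that if $c(\mathfrak{s})$ is non-torsion and has square zero, then the zero perturbation selects a chamber for every family, and that classes with different divisibilities give independent invariants. They applied this to $1$-parameter families with $b_+ = 2$. On $S^2 \times S^2$ the same spin$^c$-structures give invariants of $2$-parameter families, and hence a homomorphism
\[
\Phi : \pi_1(\Diff(S^2 \times S^2)) \to \bigoplus_{\mathfrak{s}} \mathbb{Z}.
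\]

In \cite{bt} the non-zero values come from Dolgachev surfaces, which become standard after a connected sum with $S^2 \times S^2$. We have no room for a connected sum, and use surgery on homologically essential circles instead. There are three steps.
\begin{itemize}
\item[(1)]{We construct symplectic manifolds $Z_j$ with the homology of $T^2 \times S^2$, whose canonical classes have unbounded divisibility. Each has an involution reversing two circles which generate $H_1(Z_j ; \mathbb{Z})$.}
\item[(2)]{Surgery on the first circle, with either framing, gives the manifold $W = (S^1 \times S^3) \# (S^2 \times S^2)$. The involution induces a diffeomorphism of $W$. For one of the two framings this diffeomorphism has odd $1$-parameter invariant.}
\item[(3)]{We drag the second circle across a $2$-sphere in $W$. Together with the diffeomorphism from (2), surgery on this moving circle gives an $S^2 \times S^2$-bundle over the Klein bottle with odd invariant. The base can be compressed to a sphere, which gives the required loop.}
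\end{itemize}

Section \ref{sec:sw} contains the gauge theory. Steps (1) and (2) are carried out in Section \ref{sec:z} and step (3) in Sections \ref{sec:circles} and \ref{sec:loops}. Theorem \ref{thm:main2} is proved in Section \ref{sec:spaces}.

\section{Families Seiberg--Witten invariants for $b_+ = 1$}\label{sec:sw}

\subsection{The zero chamber}

Let $Z$ be a closed, connected, oriented smooth $4$-manifold, not necessarily simply-connected. For a spin$^c$-structure $\mathfrak{s}$ with Chern class $c(\mathfrak{s})$, the Seiberg--Witten moduli space has expected dimension
\[
d(\mathfrak{s}) = \frac{c(\mathfrak{s})^2 - 2\chi(Z) - 3\sigma(Z)}{4}.
\]
Call $(Z , \mathfrak{s})$ {\em admissible} if $b_+(Z) = 1$, $c(\mathfrak{s})^2 = 0$ and $c(\mathfrak{s})$ is not torsion. The curvature $F_A$ of any connection on the determinant line then satisfies
\begin{equation}\label{equ:curv}
\| F_A \|^2_{L^2} = 2 \| F_A^+ \|^2_{L^2}.
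\end{equation}
Choose a closed $2$-form $\xi$ which pairs non-trivially with $c(\mathfrak{s})$. The Cauchy--Schwarz inequality gives a positive lower bound for $\| F_A \|_{L^2}$, and so for $\| F_A^+ \|_{L^2}$, which depends only on the metric on the support of $\xi$. Self-dual perturbations whose norm is below this bound admit no reducible solutions. We call them {\em small}. They represent the zero chamber of \cite{bt}, and all perturbations in this paper will be small.

Let $E \to B$ be a smooth family with fibre $Z$ over a closed manifold $B$, whose monodromy preserves the orientation and the isomorphism class of $\mathfrak{s}$. Choose a fibrewise metric and a generic small fibrewise perturbation. The union $\mathcal{M}(E , \mathfrak{s})$ of the moduli spaces of the fibres is a closed manifold of dimension $d(\mathfrak{s}) + \dim(B)$ \cite{ll}. It is not necessary to choose a spin$^c$-structure on the whole vertical tangent bundle: local choices differ by gauge transformations, so the local moduli spaces patch together \cite{konchar}. When $d(\mathfrak{s}) + \dim(B) = 0$, counting points gives
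\[
SW^0(E , \mathfrak{s}) \in \mathbb{Z}_2.
\]
Since the zero chamber exists over every compact base, the usual cobordism argument applies with no condition on $b_+ - \dim(B)$. Thus $SW^0(E,\mathfrak{s})$ is independent of the choices, and takes the same value on the two ends of a family over a cobordism. If $B$ is a point we write $SW^0(Z , \mathfrak{s})$.

Now take $X = S^2 \times S^2$. Let $\mathcal{S}(X)$ be the set of admissible spin$^c$-structures. Their Chern classes are the non-zero even multiples of the classes of the two factors, and $d(\mathfrak{s}) = -2$. A loop $\gamma$ in $\Diff(X)$ defines a family $E_\gamma \to S^2$ by clutching. Fix an orientation of $H^+(X)$. Then the points of $\mathcal{M}(E_\gamma , \mathfrak{s})$ have signs, and we get an integer $\Phi_{\mathfrak{s}}(\gamma)$ lifting $SW^0(E_\gamma , \mathfrak{s})$.

\begin{lemma}\label{lem:phi}
The integers $\Phi_{\mathfrak{s}}$ define a homomorphism
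\[
\Phi : \pi_1(\Diff(X)) \to \bigoplus_{\mathfrak{s} \in \mathcal{S}(X)} \mathbb{Z},
\]
and $\Phi_{f(\mathfrak{s})}(f \gamma f^{-1}) = \pm \Phi_{\mathfrak{s}}(\gamma)$ for every $f \in \Diff(X)$.
\end{lemma}
\begin{proof}
There is a family over a $3$-sphere with three open balls removed which is an oriented cobordism from $E_\gamma \sqcup E_{\gamma'}$ to $E_{\gamma\gamma'}$. This proves additivity. The formula for conjugates holds because $f$ induces an isomorphism $E_\gamma \cong E_{f\gamma f^{-1}}$.

Fix a fibrewise metric on $E_\gamma$, with scalar curvature $s$. By the Weitzenb\"ock formula, solutions of the unperturbed equations satisfy
\begin{equation}\label{equ:weitz}
\| F_A^+ \|^2_{L^2} \le C \int_X \min(s,0)^2
\end{equation}
for a universal constant $C$. Together with (\ref{equ:curv}) this bounds $c(\mathfrak{s})$. So the unperturbed moduli space is empty for all but finitely many $\mathfrak{s}$. By compactness an empty moduli space remains empty under a sufficiently small perturbation, and then $\Phi_{\mathfrak{s}}(\gamma) = 0$.
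\end{proof}

\subsection{A surgery formula for families}

Write $S^1 = \mathbb{R}/\mathbb{Z}$. A {\em tube} in $Z$ is an orientation preserving embedding $e : S^1 \times D^3 \to Z$. We always assume that some class in $H^1(Z ; \mathbb{Z})$ evaluates to $1$ on its core $e(S^1 \times \{0\})$. Let $Z^\circ$ be the complement of the interior of the tube and let
\[
Z_e = Z^\circ \cup_e (D^2 \times S^2)
\]
be the result of surgery. By our assumption the sphere $e(\{0\} \times S^2)$ is null-homologous in $Z^\circ$. Hence the inclusions give isometries $H_2(Z ; \mathbb{Z}) \cong H_2(Z^\circ ; \mathbb{Z}) \cong H_2(Z_e ; \mathbb{Z})$, and $\mathfrak{s}|_{Z^\circ}$ has a unique extension $\mathfrak{s}_e$ to $Z_e$. If $(Z , \mathfrak{s})$ is admissible then so is $(Z_e , \mathfrak{s}_e)$, and $d(\mathfrak{s}_e) = d(\mathfrak{s}) - 1$.

Let $\mathfrak{t}$ be the spin structure on $S^1 \times D^3$ whose restriction to the boundary extends over $D^2 \times S^2$. On the tube we can write $\mathfrak{s} = \mathfrak{t} \otimes L$, and a spin$^c$-connection $A$ determines a connection on the line bundle $L$. Let $\hol_e(A) \in U(1)$ be its holonomy around the core. This is gauge invariant, and its square is the holonomy of the determinant line.

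We will change the parametrisation of tubes by the two maps
\[
\kappa(\theta , x) = (-\theta , -x), \qquad G(\theta , x) = (\theta , R_\theta x),
\]
where $R_\theta$ is rotation through $2\pi\theta$ about a fixed axis. The map $\kappa$ extends from the boundary to $D^2 \times S^2$ as $(z,x) \mapsto (\bar{z} , -x)$, so it preserves $\mathfrak{t}$. The map $G$ exchanges the two spin structures. Therefore
\begin{equation}\label{equ:hol}
\hol_{e\kappa}(A) = \hol_e(A)^{-1}, \qquad \hol_{eG}(A) = -\hol_e(A).
\end{equation}

\begin{definition}
A {\em family of tubes} $\mathbf{e}$ in $E \to B$ is a smoothly varying choice, in each fibre, of an unordered pair of tubes $\{ e , e\kappa \}$.
\end{definition}

Fibrewise surgery on $\mathbf{e}$ gives a family $E_{\mathbf{e}} \to B$ with fibre $Z_e$. A family of tubes also determines a double cover of $B$. Let $\mathbb{T} \to B$ be the associated bundle with fibre $U(1)$, on which $\mathbb{Z}_2$ acts by inversion. It has sections $\sigma_+, \sigma_-$ given by $1$ and $-1$. By (\ref{equ:hol}), holonomy is a map
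\[
\hol : \mathcal{M}(E , \mathfrak{s}) \to \mathbb{T}
\]
over $B$. When the moduli space is $1$-dimensional, let $h(E , \mathfrak{s} , \mathbf{e}) \in \mathbb{Z}_2$ be the intersection number of this map with $\sigma_+$. It does not depend on the metric or the small perturbation, since holonomy extends over the cobordism between two choices.

The next result is a families version of the surgery formula of Ozsv\'ath--Szab\'o \cite[\S 2]{os}. Formulas of this kind for $1$-parameter families were obtained by Qiu \cite{qiu}. We give the argument in order to check that the zero chamber is respected.

\begin{proposition}\label{prop:surgery}
Suppose that $(Z , \mathfrak{s})$ is admissible and $d(\mathfrak{s}) + \dim(B) = 1$. Then
\[
SW^0(E_{\mathbf{e}} , \mathfrak{s}_e) = h(E , \mathfrak{s} , \mathbf{e}).
\]
\end{proposition}
\begin{proof}
We use the compactness and gluing theorems for monopoles on manifolds with cylindrical ends \cite[Chapter 4]{nic}, in the following unobstructed case. Suppose that the solutions on a separating $3$-manifold form a Morse--Bott manifold of reducibles, with no non-constant finite energy trajectories. Suppose that the finite energy moduli spaces of the two sides are regular and that their limit maps are transverse. Then for a long neck the moduli space of the closed manifold is regular, and is the fibre product of the two based moduli spaces, divided by $U(1)$. The glued solutions converge on each side to the given ones as the neck grows. In our situation the metric and perturbation on a compact part of one side depend on a point of $B$. The statement is local in $B$, and the parameter only adds a finite-dimensional summand to the domain of the linearised equations.

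Give $S^1 \times S^2$ the product metric. Give $N_0 = S^1 \times D^3$ and $N_1 = D^2 \times S^2$ metrics of positive scalar curvature which are $\kappa$-invariant and cylindrical near the boundary. We do not perturb the equations on these pieces or on the neck. On $S^1 \times S^2$ the solutions are the flat connections with zero spinor. Holonomy identifies their moduli space with $U(1)$, and it is Morse--Bott because the Dirac operators are invertible. The Chern--Simons--Dirac functional is gauge invariant and is constant on this circle, so all finite energy trajectories are constant.

Attach cylindrical ends to $N_0$ and $N_1$. Positive scalar curvature forces a finite energy solution to have zero spinor. The intersection forms vanish, so the connection is flat. These solutions are regular, since the Dirac operators are invertible and there are no self-dual $L^2$-harmonic forms. For $N_0$ the limit map is a diffeomorphism from the moduli space to $U(1)$. For $N_1$ the moduli space is one point, with limit $1 \in U(1)$.

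Now choose a fibrewise metric with a cylindrical end on the family with fibre $Z^\circ$. We can take the form $\xi$ in the definition of smallness to be supported in $Z^\circ$, locally over $B$. So the lower bound for $\| F_A^+ \|_{L^2}$ is independent of the length of the neck and of the choice of $N_0$ or $N_1$. It also holds for finite energy solutions on $Z^\circ$. Choose a generic compactly supported perturbation below this bound. It lies in the zero chamber for both $E$ and $E_{\mathbf{e}}$, for every neck length. The parametrised finite energy moduli space $\mathcal{M}^\circ$ of $Z^\circ$ consists of irreducibles. It is therefore regular, and its limit map $\partial : \mathcal{M}^\circ \to \mathbb{T}$ is transverse to $\sigma_+$. It is compact because there are no non-constant trajectories to break off.

The solutions on $N_0$ and $N_1$ have stabiliser $U(1)$, so no gluing parameter remains. For long necks we obtain
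\[
\mathcal{M}(E , \mathfrak{s}) \cong \mathcal{M}^\circ, \qquad \mathcal{M}(E_{\mathbf{e}} , \mathfrak{s}_e) \cong \partial^{-1}(\sigma_+).
\]
Under the first identification $\hol$ converges uniformly to $\partial$, since on $N_0$ the solutions converge to flat connections. So these two maps are homotopic for a long neck, and they have the same intersection number with $\sigma_+$.
\end{proof}

For a diffeomorphism $f$ of $Z$, let $E(f) \to S^1$ be the mapping torus, obtained from $[0,1] \times Z$ by identifying $(0,z)$ with $(1,f(z))$. Suppose that $\rho \in \Diff(Z)$ preserves $\mathfrak{s}$ and {\em reverses} a tube $e$, by which we mean $\rho e = e \kappa$. Then $e$ defines a family of tubes $\mathbf{e}_0$ in $E(\rho)$. We also have $\rho (eG) \kappa = eG^{-1}$. Since $\pi_1(SO(3)) = \mathbb{Z}_2$, the tubes $eG$ and $eG^{-1}$ are joined by a path of tubes with the same core and the same image. Such a path defines a second family of tubes $\mathbf{e}_1$ in $E(\rho)$. The two surgered families are the mapping tori of diffeomorphisms $\rho_0$ of $Z_e$ and $\rho_1$ of $Z_{eG}$, both equal to $\rho$ on $Z^\circ$.

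\begin{proposition}\label{prop:two}
If $(Z , \mathfrak{s})$ is admissible and $d(\mathfrak{s}) = 0$, then
\[
SW^0(E(\rho_0) , \mathfrak{s}_e) + SW^0(E(\rho_1) , \mathfrak{s}_{eG}) = SW^0(Z , \mathfrak{s}) \in \mathbb{Z}_2.
\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop:surgery} and (\ref{equ:hol}), the terms on the left are the intersection numbers of the holonomy map of $\mathbf{e}_0$ with $\sigma_+$ and $\sigma_-$. Here $\mathbb{T}$ is a Klein bottle, in which $\sigma_+ + \sigma_-$ is homologous mod $2$ to a fibre. The intersection number with a fibre is the mod $2$ degree of $\mathcal{M}(E(\rho) , \mathfrak{s}) \to S^1$, which is $SW^0(Z , \mathfrak{s})$.
\end{proof}

\section{Symplectic $4$-manifolds which become standard after one surgery}\label{sec:z}

\subsection{Construction}

Let $\iota$ be the rotation of $S^2$ through $\pi$, with fixed points $x_1, x_2$. Choose a closed disc $D \subset S^2$ disjoint from $\iota(D)$. Let $\mathcal{A}$ be the closed annulus between the two discs, so that $x_1 , x_2 \in \mathcal{A}$. Define an orientation reversing involution of $S^1 \times S^2$ by $r(m , x) = (-m , \iota(x))$.

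Identify $V = S^1 \times D$ with the exterior of an unknot $U \subset S^3$, in such a way that the circles $S^1 \times \{a\}$, $a \in \partial D$, are meridians of $U$. Present $U$ as the closure of the $2$-strand braid with one crossing, and let $C \subset V$ be the braid axis. A disc spanning $C$ meets $U$ twice. So it meets $V$ in a pair of pants $P$ with
\[
\partial P = C \cup (S^1 \times \{a_1\}) \cup (S^1 \times \{a_2\})
\]
for two points $a_1, a_2 \in \partial D$. For $j \ge 1$, surgery on $C$ with coefficient $-1/(2j)$ adds $2j$ full twists to the braid. It turns $V$ into the exterior $V_j$ of the torus knot $T(2,4j+1)$, with the same meridians. This knot is fibred and has genus $2j$.

Replace $V$ and $r(V)$ by two copies of $V_j$, glued in by the identity and by $r$ respectively. We obtain a closed $3$-manifold
\[
Y_j = V_j \cup (S^1 \times \mathcal{A}) \cup V_j,
\]
to which $r$ extends by exchanging the two copies. Set
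\[
Z_j = S^1 \times Y_j, \qquad \rho(t , y) = (-t , r(y)).
\]
Then $\rho$ preserves orientation. In the coordinates $(t,m,x)$ on $T^2 \times \mathcal{A} \subset Z_j$, consider the disjoint circles
\[
\ell_1 = \{0\} \times S^1 \times \{x_1\}, \qquad \ell_2 = S^1 \times \{0\} \times \{x_2\}.
\]
Near $x_1$ and $x_2$ there are coordinates in which $\iota = -1$. Using these we get disjoint product tubes $e_1 , e_2$ with cores $\ell_1 , \ell_2$, both of which are reversed by $\rho$.

\begin{proposition}\label{prop:z}
The manifold $Z_j$ has the following properties.
\begin{itemize}
\item[(1)]{$H_1(Z_j ; \mathbb{Z})$ is freely generated by $\ell_1 , \ell_2$, and $b_+(Z_j) = b_-(Z_j) = 1$.}
\item[(2)]{$\rho$ acts trivially on $H^2(Z_j ; \mathbb{Z})$.}
\item[(3)]{There is an admissible spin$^c$-structure $\mathfrak{s}_j$ with $d(\mathfrak{s}_j) = 0$ and $SW^0(Z_j , \mathfrak{s}_j) = 1$, such that $c(\mathfrak{s}_j)$ is $2(4j-1)$ times a primitive class.}
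\end{itemize}
\end{proposition}
\begin{proof}
Let $\mu$ and $\lambda$ be the classes of $S^1$ and $\partial D$ in $H_1(S^1 \times \mathcal{A} ; \mathbb{Z})$. The boundary of a fibre of the first copy of $V_j$ has class $\lambda + \nu\mu$ for some integer $\nu$. Since $r$ acts as $-1$ on this homology group, the fibres of the second copy have the same boundary slope. So the two fibrations extend across $S^1 \times \mathcal{A}$ to a fibration $Y_j \to S^1$. Its fibre $F$ has genus $4j$, it has a section in the class $\mu$, and $H_1(Y_j ; \mathbb{Z}) = \mathbb{Z}\mu$. Hence $H_2(Z_j ; \mathbb{Z})$ is freely generated by $F$ and $T = T^2 \times \{x_1\}$, with $F^2 = T^2 = 0$ and $F \cdot T = 1$. This proves (1). The involution $\rho$ fixes the class $T$, and an isometry of this lattice which fixes $T$ is the identity. This proves (2).

The manifold $Z_j$ is an $F$-bundle over a torus. By Thurston's construction \cite{thu} it has a symplectic form $\omega$ which is positive on the fibres and on $T$, with canonical class $K$ dual to $(2 \cdot 4j - 2) T$. Let $\mathfrak{s}_j$ be the canonical spin$^c$-structure, so $c(\mathfrak{s}_j) = -K$. By Taubes \cite{tau1,tau2}, its invariant is $\pm 1$ in the chamber containing the large positive multiples of $\omega$. For a compatible metric, the wall consists of the perturbations whose pairing with $\omega$ is a certain positive multiple of $c(\mathfrak{s}_j) \cdot [\omega]$. As $c(\mathfrak{s}_j) \cdot [\omega] < 0$, the zero perturbation lies in Taubes' chamber. This proves (3).
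\end{proof}

\subsection{Surgery on the first circle}

The following lemma is an analogue for framing $0$ of Gompf's fishtail lemma \cite{gom}. It is closely related to Iwase's description of Gluck twists as torus surgeries \cite{iwa}.

\begin{lemma}\label{lem:even}
Let $T^2 \times D^2$ be embedded in a $4$-manifold $M$, with meridian $\mu = \{pt\} \times \partial D^2$. Let $\gamma$ be an essential simple closed curve on $T^2 \times \{1\}$. Suppose that $\gamma$ bounds a properly embedded disc $\Delta$ in the complement of the interior of $T^2 \times D^2$, and that the normal vector field of $\gamma$ in $T^2 \times \{1\}$ extends to a nowhere vanishing normal vector field on $\Delta$. Then for any integer $n$, removing $T^2 \times D^2$ and gluing it back with meridian $\mu + 2n\gamma$ gives a manifold diffeomorphic to $M$.
\end{lemma}
\begin{proof}
Write $T^2 \times D^2 = Q \times [0,1]$, where $Q = T^2 \times [0,1]$, with $\gamma$ lying in the torus $T^2 \times \{1/2\}$ of the top face $Q \times \{1\}$. A neighbourhood of $\Delta$ is a $2$-handle attached along $\gamma$, with the framing given by this torus. Let $N$ be the union of $Q \times [0,1]$ and the handle. It is a cobordism, a product along the sides, from $Q$ to
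\[
Q' = (S^1 \times D^2) \# (S^1 \times D^2),
\]
and $\gamma$ is parallel to the meridians of both solid tori.

Let $\tau$ be the twist of $Q$, supported in $T^2 \times (0,1/4)$, defined by the loop of translations of $T^2$ in the direction of $\gamma$. The surgery in the statement amounts to cutting out $N$ and regluing it by $\tau^{\pm 2n}$ on the bottom face and the identity on the other faces. The diffeomorphism $\tau \times \mathrm{id}$ extends by the identity over the handle. Using it, we may instead reglue $N$ by an even power of the corresponding twist $\tau'$ of the top face $Q'$.

The twist $\tau'$ is supported in a collar of the boundary of the first solid torus, and is defined by the loop of rotations of the $D^2$ factor. These rotations act on the whole solid torus and preserve a ball centred on its core. Form the connected sum at this ball. Then $\tau'$ is isotopic, relative to $\partial Q'$, to the twist along the connected sum sphere by a loop of rotations. The square of this sphere twist is isotopic to the identity, as $\pi_1(SO(3)) = \mathbb{Z}_2$. So the regluing does not change $M$.
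\end{proof}

\begin{proposition}\label{prop:standard}
For every $j$, surgery on either of the tubes $e_1$, $e_1 G$ turns $Z_j$ into
\[
W = (S^1 \times S^3) \# (S^2 \times S^2).
\]
\end{proposition}
\begin{proof}
Let $e = e_1 G^\epsilon$ with $\epsilon \in \{0,1\}$. This tube lies in $T^2 \times \mathcal{A}$, so we can also regard it as a tube in $Z_0 = T^2 \times S^2$. The manifold $(Z_j)_e$ is obtained from $(Z_0)_e$ by surgeries on the tori $S^1 \times C$ and $S^1 \times r(C)$. The first surgery replaces the meridian $\mu_C$ by $\mu_C - 2j\gamma$, where $\gamma$ is the push-off of $\{0\} \times C$ along $\{0\} \times P$. We will find a disc $\Delta$ for $\gamma$ as in Lemma \ref{lem:even}.

The normal space to $\ell_1$ is $\mathbb{R}\partial_t \oplus T_{x_1}S^2$. The axis in the definition of $G$ does not affect the surgered manifold, so we take it to be spanned by a unit vector $v \in T_{x_1} S^2$. Then the two circles $e(S^1 \times \{\pm v\})$ have the form $\{0\} \times S^1 \times \{ b_{\pm} \}$, where $b_\pm$ lie on the boundary of a small disc around $x_1$. Choose disjoint arcs in $\mathcal{A}$, outside this disc, from $a_1$ to $b_+$ and from $a_2$ to $b_-$. Let $\Delta$ be the union of the following pieces:
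\begin{itemize}
\item[(i)]{the part of $\{0\} \times P$ outside a tubular neighbourhood of $S^1 \times C$;}
\item[(ii)]{the products of $\{0\} \times S^1$ with the two arcs;}
\item[(iii)]{the two discs $D^2 \times \{\pm v\}$ in the copy of $D^2 \times S^2$ added by the surgery.}
\end{itemize}
This is an embedded disc with boundary $\gamma$.

The pieces (i) and (ii) lie in the slice $t = 0$, so $\partial_t$ is a nowhere vanishing normal field on them. Along $\gamma$ it is the field required in Lemma \ref{lem:even}. The obstruction to extending it over $\Delta$ is the sum of its relative Euler numbers on the two discs (iii). Reflection of $S^2$ in the plane $v^\perp$ commutes with $R_\theta$ and fixes $\partial_t$. It therefore gives an orientation reversing diffeomorphism of $D^2 \times S^2$ which exchanges the two discs together with their boundary vector fields. So the two Euler numbers are opposite, and the obstruction vanishes.

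The disc $\Delta$ is disjoint from $S^1 \times r(V)$. So Lemma \ref{lem:even} shows that the surgery on $S^1 \times C$ has no effect, whether or not the other surgery has been performed. The same construction with $r(P)$ in place of $P$ removes the surgery on $S^1 \times r(C)$. Hence $(Z_j)_e \cong (Z_0)_e$.

Finally, write $Z_0 = S^1 \times Y$ with $Y = S^1 \times S^2$, so that $\ell_1$ is the first factor times a point $y \in Y$. A circle action on $Y$ rotating $S^2$ and fixing $y$ gives a diffeomorphism of $Z_0$ which exchanges the two framings of $\ell_1$. So we may take $\epsilon = 0$. Then $(Z_0)_e$ is the boundary of $Y^\circ \times D^2$, where $Y^\circ$ is $Y$ with an open ball removed. This $5$-manifold is the boundary connected sum of $S^1 \times D^4$ and $S^2 \times D^3$, and its boundary is $W$.
\end{proof}

\begin{remark}
Surgeries on circles in $S^1 \times Y$ include Scharlemann's manifold, which Akbulut proved to be standard \cite{akb}. Generalisations of Akbulut's theorem, which overlap with Proposition \ref{prop:standard}, were given by Tange \cite{tan}.
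\end{remark}

\begin{proposition}\label{prop:phi}
For each $j \ge 1$ there exist $f \in \Diff(W)$, a tube $e$ in $W$ and an admissible spin$^c$-structure $\mathfrak{s}$ on $W$ such that:
\begin{itemize}
\item[(1)]{the core of $e$ generates $\pi_1(W)$ and $f$ reverses $e$;}
\item[(2)]{$f$ acts trivially on $H_2(W ; \mathbb{Z})$;}
\item[(3)]{$c(\mathfrak{s})$ is $2(4j-1)$ times a primitive class and $SW^0(E(f) , \mathfrak{s}) = 1$.}
\end{itemize}
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:two} to $(Z_j , \mathfrak{s}_j)$, $\rho$ and $e_1$. By Proposition \ref{prop:z}, one of $\rho_0, \rho_1$ has invariant $1$. Call it $f$. By Proposition \ref{prop:standard} it is a diffeomorphism of $W$. As $W$ has an orientation reversing diffeomorphism, we may assume that this identification preserves orientation. Since $f$ agrees with $\rho$ outside the surgery region, it acts trivially on $H_2(W ; \mathbb{Z})$ and reverses $e = e_2$. The core $\ell_2$ generates $H_1(W ; \mathbb{Z}) = \pi_1(W) = \mathbb{Z}$.
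\end{proof}

\section{Loops of circles in $(S^1 \times S^3) \# (S^2 \times S^2)$}\label{sec:circles}

Fix a tube $e$ in $W$ whose core $\ell$ generates $\pi_1(W)$. A loop $\alpha$ of maps $S^1 \to W$ based at $\ell$ is a map from a torus to $W$. We call its homology class $[\alpha] \in H_2(W ; \mathbb{Z})$ the {\em sweep} of $\alpha$. The sweep of a loop of tubes is the sweep of its cores. The derivatives of a loop of tubes at the point $(0,0)$ form a loop in the oriented frame bundle $\Fr(W)$, which we call its {\em track}.

\begin{lemma}\label{lem:push}
For each $a \in H_2(W ; \mathbb{Z})$ there is a loop $\Lambda$ in $\Diff(W)$, based at the identity, such that the loop of tubes $\Lambda e$ has sweep $a$ and null-homotopic track.
\end{lemma}
\begin{proof}
Let $B_1, B_2$ be open balls in $X = S^2 \times S^2$ with disjoint closures. Then $W$ is the union of $X \setminus (B_1 \cup B_2)$ and a handle $S^3 \times [0,1]$. Put $X_1 = X \setminus B_1$. Restriction to $\overline{B_2}$ gives a fibre sequence
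\[
\Diff_\partial( X_1 \setminus B_2 ) \to \Diff_\partial(X_1) \to \Emb^+(D^4 , X_1) \simeq \Fr(X_1).
\]
Since $X$ is spin, $a \in H_2(X ; \mathbb{Z}) = \pi_2(X_1)$ lifts to $\pi_2(\Fr(X_1))$. Let $\Lambda$ be the image of a lift under the connecting homomorphism, extended by the identity over the handle. It fixes a frame in the handle, so it moves every frame along a null-homotopic loop.

The sweep of $\Lambda e$ depends only on the homotopy class of $\ell$. So we may assume that $\ell$ consists of an arc in the handle and an arc $\delta$ from $\partial B_1$ to $\partial B_2$. Extend $\delta$ to the centre of $B_2$. By construction $\Lambda$ bounds a disc in $\Diff_\partial(X_1)$ which carries the centre of $B_2$ over a sphere in the class $a$. Applying this disc of diffeomorphisms to $\delta$ gives a homology between that sphere and the surface swept out by $\delta$ under $\Lambda$. So the sweep is $\pm a$, and we reverse $\Lambda$ if necessary.
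\end{proof}

Homotopy classes of loops of embedded circles in a $4$-manifold are in general not determined by their classes as loops of maps. The difference is measured by the Dax invariant \cite{dax,kos}, and in $S^1 \times S^3$ it is infinitely generated \cite{bg}. The next lemma shows that it disappears in $W$.

\begin{lemma}\label{lem:dax}
Two loops of tubes based at $e$ with the same sweep and with null-homotopic tracks are homotopic.
\end{lemma}
\begin{proof}
Let $LW$ be the space of smooth maps $S^1 \to W$. Evaluation at $0$ gives an exact sequence
\[
\pi_2(W) \buildrel 1 - \ell \over \longrightarrow \pi_2(W) \longrightarrow \pi_1(LW , \ell) \longrightarrow \pi_1(W).
\]
Since $\pi_2(W) = \mathbb{Z}[\pi_1(W)] \otimes H_2(W ; \mathbb{Z})$, the cokernel of the first map is $H_2(W ; \mathbb{Z})$. Thus an element of $\pi_1(LW , \ell)$ with trivial image in $\pi_1(W)$ is determined by its sweep.

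Let $\mathcal{K}$ be the kernel of $\pi_1(\Emb(S^1 , W) , \ell) \to \pi_1(LW , \ell)$. We claim that $\mathcal{K}$ is trivial. A generic $2$-parameter family of maps $S^1 \to W$ consists of embeddings, apart from finitely many immersions with one double point at which the two tangent lines are distinct. So $\mathcal{K}$ is generated by {\em meridians}: loops which follow a path of embeddings until they are close to such an immersion, go once around the codimension $2$ stratum of such immersions, and return. The double point divides the circle into two loops, of degrees $n$ and $1-n$ in $\pi_1(W) = \mathbb{Z}$. Homotopic embeddings of a figure eight in a $4$-manifold are isotopic, so the pair $\{n , 1-n\}$ determines the component of the stratum. It therefore determines the meridian up to conjugation and inversion.

First we show that $\mathcal{K}$ is abelian. Extend the path in a meridian to an ambient isotopy, and pull back by this isotopy. The meridian becomes a loop which moves $\ell$ only in a neighbourhood of an arc with both ends on $\ell$, and this neighbourhood can be taken arbitrarily thin. For two meridians the arcs can be made disjoint by general position. Hence any two meridians commute.

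Next we write each meridian as a commutator. Take spheres $S_1 = S^2 \times \{pt\}$ and $S_2 = \{pt\} \times S^2$ in $W \setminus \ell$, meeting transversely in one point. Choose disjoint intervals $I_1, I_2 \subset S^1 \setminus \{0\}$, and disjoint arcs in general position from $\ell(I_i)$ to $S_i$. Let $\alpha_i$ be the loop of embeddings which pushes $I_i$ out along its arc, passes it once over $S_i$, and brings it back. Performing the two motions independently gives a torus of maps. Exactly one of them is not an embedding, namely the one for which both intervals pass through $S_1 \cap S_2$, and there the torus is transverse to the stratum. So the commutator of $\alpha_1$ and $\alpha_2$ is a meridian. Winding the second arc around $W$ realises every value of $n$.

By Lemma \ref{lem:push} and the first paragraph, $\alpha_i = (\Lambda_i \ell) k_i$ for some loop of diffeomorphisms $\Lambda_i$ and some $k_i \in \mathcal{K}$. The loop $\Lambda_i \ell$ is central, since applying $\Lambda_i$ to any loop of embeddings gives a torus of embeddings. Thus the commutator of $\alpha_1$ and $\alpha_2$ equals that of $k_1$ and $k_2$, which is trivial. So all meridians are trivial, and the claim follows.

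Now compose one of the two given loops with the inverse of the other. By what we have shown, the resulting loop of cores is null-homotopic through embeddings. So the loop of tubes is homotopic to a loop of normal framings of $\ell$. Since $\pi_2(SO(3)) = 0$, such a loop is determined by its value at $0$ in $\pi_1(SO(3))$. This group injects into $\pi_1(\Fr(W))$ because $W$ is spin. The track is null-homotopic, so the loop is trivial.
\end{proof}

\section{Infinitely many loops of diffeomorphisms}\label{sec:loops}

\begin{proposition}\label{prop:loops}
Let $X = S^2 \times S^2$. For each $j \ge 1$ there exist $\gamma_j \in \pi_1(\Diff(X))$ and $\mathfrak{u}_j \in \mathcal{S}(X)$ such that $c(\mathfrak{u}_j)$ has divisibility $2(4j-1)$ and $\Phi_{\mathfrak{u}_j}(\gamma_j)$ is odd.
\end{proposition}
\begin{proof}
Take $f$, $e$ and $\mathfrak{s}$ from Proposition \ref{prop:phi}. Choose $a \in H_2(W ; \mathbb{Z})$ with $\langle c(\mathfrak{s}) , a \rangle = 2(4j-1)$. Let $\Lambda$ be the loop given by Lemma \ref{lem:push}, and define two loops of tubes by
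\[
\alpha(u) = \Lambda_u e, \qquad \alpha'(u) = f \alpha(-u) \kappa, \qquad u \in S^1.
\]
Both are based at $e$, since $f e \kappa = e$, and both have null-homotopic track. The torus swept out by $\alpha'$ is the image under $f$ of the torus swept out by $\alpha$, with both coordinates reversed. So $[\alpha'] = f_*(a) = a$. By Lemma \ref{lem:dax} there are tubes $e_{s,u}$, for $(s,u) \in [0,1] \times S^1$, with $e_{0,u} = \alpha(u)$ and $e_{1,u} = \alpha'(u)$.

Let $B$ be the Klein bottle obtained from $[0,1] \times S^1$ by identifying $(0,u)$ with $(1,-u)$. Let $E \to B$ be the pullback of $E(f)$ under the projection $(s,u) \mapsto s$. Since $e_{1,-u} = f e_{0,u} \kappa$, the tubes $e_{s,u}$ define a family of tubes $\mathbf{e}$ in $E$. The fibre of $E_{\mathbf{e}}$ is $X$. Indeed, the core of $e$ is isotopic to $S^1 \times \{pt\}$ in the summand $S^1 \times S^3$, and surgery on this circle with either framing turns $S^1 \times S^3$ into $S^4$. Let $\mathfrak{u}_j = \mathfrak{s}_e$. Its Chern class has the required divisibility.

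We compute $h(E , \mathfrak{s} , \mathbf{e})$ using generic data pulled back from $E(f)$. The moduli space of $E(f)$ consists of an odd number of regular solutions $(A_i , \psi_i)$, lying over points $s_i \in (0,1)$. So $\mathcal{M}(E , \mathfrak{s})$ is regular and consists of an odd number of circles. On the $i$-th circle the holonomy map is
\[
u \mapsto \hol_{e_{s_i , u}}(A_i) \in U(1).
\]
Its square is the holonomy of a fixed connection on the determinant line around a loop of circles with sweep $a$. By Stokes' theorem the square has degree $\pm \langle c(\mathfrak{s}) , a \rangle$. So the map itself has odd degree $\pm(4j-1)$. Proposition \ref{prop:surgery} now gives
\[
SW^0(E_{\mathbf{e}} , \mathfrak{u}_j) = h(E , \mathfrak{s} , \mathbf{e}) = 1.
\]

Over the circle $\{0\} \times S^1 \subset B$ the family $E_{\mathbf{e}}$ is trivial, because $\Lambda_u$ induces a diffeomorphism $W_e \to W_{\alpha(u)}$ depending smoothly on $u \in S^1$. This circle is two-sided. Attach a $2$-handle to $B \times [0,1]$ along its copy in $B \times \{1\}$. The result is a cobordism from $B$ to $S^2$, and the family extends over it, with monodromy preserving $\mathfrak{u}_j$. The restriction to $S^2$ is $E_{\gamma_j}$ for some loop $\gamma_j$. By cobordism invariance $SW^0(E_{\gamma_j} , \mathfrak{u}_j) = 1$.
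\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
The image of $\Phi$ is a subgroup of a countable free abelian group, so it is free. By Proposition \ref{prop:loops} it is not contained in a sum of finitely many of the summands. Hence it is isomorphic to $\mathbb{Z}^\infty$.

Given finitely many loops, there is a bound on the divisibility of the classes $c(\mathfrak{s})$ for which $\Phi_{\mathfrak{s}}$ is non-zero on one of them. By Lemma \ref{lem:phi} the same bound holds on the $\pi_0(\Diff(X))$-submodule which they generate. This submodule does not contain $\gamma_j$ for large $j$.
\end{proof}

\section{Spaces of metrics, embeddings and symplectic forms}\label{sec:spaces}

Let $\mathcal{U}$ be the space of metrics on $X = S^2 \times S^2$ for which the unperturbed Seiberg--Witten equations have no solution, for any $\mathfrak{s} \in \mathcal{S}(X)$. It is invariant under $\Diff(X)$.

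\begin{lemma}\label{lem:psi}
There is a homomorphism $\Psi : H_1(\mathcal{U} ; \mathbb{Z}) \to \bigoplus_{\mathfrak{s} \in \mathcal{S}(X)} \mathbb{Z}$ such that $\Psi(\gamma_* g) = \Phi(\gamma)$ for every $g \in \mathcal{U}$ and every loop $\gamma$ in $\Diff(X)$ based at the identity.
\end{lemma}
\begin{proof}
The space of all metrics is contractible, so a $1$-cycle in $\mathcal{U}$ bounds a family of metrics over a compact oriented surface. Define $\Psi_{\mathfrak{s}}$ to be the signed count of solutions over this surface, for a generic perturbation so small that there are still none over the boundary. Two choices of surface give the same count, because the product family over a closed surface has invariant zero: for a constant generic metric and perturbation its moduli space is empty, as $d(\mathfrak{s}) = -2$. A cycle which bounds in $\mathcal{U}$ has count zero. Only finitely many $\Psi_{\mathfrak{s}}$ are non-zero on a given cycle, as in Lemma \ref{lem:phi}.

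Now give $E_\gamma$ the constant metric $g$ over one hemisphere. Over the other hemisphere a fibrewise metric is a disc of metrics bounding the loop $\gamma_* g$. All solutions lie over this disc. So $\Psi(\gamma_* g) = \Phi(\gamma)$, for a suitable orientation convention.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
In each case it suffices to factor $\Phi$ through the map on fundamental groups induced by the action of $\Diff(X)$. The image of the resulting homomorphism is then a subgroup of $\bigoplus_{\mathfrak{s}} \mathbb{Z}$ of infinite rank.

(1) By (\ref{equ:curv}) and (\ref{equ:weitz}), both spaces of metrics are contained in $\mathcal{U}$. So Lemma \ref{lem:psi} applies.

(2) We may take the base embedding to be a factor $S$ on which infinitely many of the classes $c(\mathfrak{u}_j)$ are non-zero. In this part we restrict $\Phi$, $\Psi$ and the definition of $\mathcal{U}$ to those $\mathfrak{s}$ with $\langle c(\mathfrak{s}) , S \rangle \neq 0$. The restricted $\Phi$ still has image of infinite rank.

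Given a compact family of embeddings isotopic to $S$, choose flat Euclidean structures on their normal bundles, tubular neighbourhoods, and metrics on $X$ which are standard on these neighbourhoods. Here standard means the product of the round metric on $S^2$ with a fixed rotationally symmetric metric on $D^2$ which is cylindrical near the boundary. Each of these choices is from a contractible space. Now stretch the cylindrical region to length $R$. The scalar curvature is positive there, so (\ref{equ:curv}) and (\ref{equ:weitz}) bound $\| F_A \|^2_{L^2}$ for all solutions, independently of $R$ and $\mathfrak{s}$. On the other hand the stretched region is fibred by spheres homologous to $S$. As in \cite{km}, this gives
\[
\| F_A \|^2_{L^2} \ge C' R \, \langle c(\mathfrak{s}) , S \rangle^2
\]
with $C' > 0$. So for large $R$ the whole family of metrics lies in $\mathcal{U}$. Applying this to loops and to homotopies of loops gives a homomorphism $\pi_1(\Emb(S^2 , X)) \to H_1(\mathcal{U} ; \mathbb{Z})$. For a loop of embeddings induced by $\gamma \in \pi_1(\Diff(X))$ we can use the metrics $\gamma_* g$, where $g$ is one sufficiently stretched metric. So composing with $\Psi$ recovers $\Phi$.

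(3) Let $\Diff_0(X)$ be the identity component and $H \subset \Diff_0(X)$ the stabiliser of the product form. By Moser's theorem the space in question is $\Diff_0(X)/H$. By Gromov \cite{gro}, $H$ is homotopy equivalent to $SO(3) \times SO(3)$. So the fundamental group of the space is the quotient of $\pi_1(\Diff(X))$ by a finite subgroup, on which $\Phi$ vanishes.
\end{proof}

\end{document}
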